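# The Griffiths–Harris conjectures on degrees of curves and on the Abel–Jacobi map

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^4$ be a very general complex hypersurface of degree $d\ge 6$. We prove two conjectures of Griffiths and Harris: the Abel–Jacobi map of $X$ is zero, and every curve on $X$ has degree divisible by $d$. We prove the analogous statements for odd-dimensional hypersurfaces, in the optimal range of degrees, and for complete intersections. The proof uses differential forms in characteristic $p$ to control the integral cohomology of Zariski open subsets of $X$.

## 1. Introduction

In 1985 Griffiths and Harris [GH] proposed a series of conjectures extending the Noether–Lefschetz theorem to threefolds. We prove two of them.

**Theorem A.** *Let $X\subset\mathbb P^4_{\mathbb C}$ be a very general hypersurface of degree $d\ge6$. Then:*

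1. *the Abel–Jacobi map $CH^2(X)_{\rm hom}\to J(X)$ is zero;*
2. *the degree of every curve on $X$ is divisible by $d$.*

This is the first case of a more general result.

**Theorem B.** *Let $X$ be a very general complex complete intersection of dimension $2m-1\ge3$ in projective space. Let $d_1\ge\dots\ge d_s\ge2$ be its multidegree and $D=d_1\cdots d_s$ its degree. Assume one of the following:*

- *$s=1$ and $(m-1)(d_1-2)\ge4$;*
- *$s\ge2$, the multidegree is not of the form $(d,2)$, $(d,2,2)$ or $(2,2,2,2)$, and $X$ is not a threefold of multidegree $(3,3)$.*

*Then:*

1. *the Abel–Jacobi map $AJ\colon CH^m(X)_{\rm hom}\to J(X)$ is zero;*
2. *every subvariety of $X$ of dimension at least $m-1$ has degree divisible by $D$.*

Thus the integral Hodge classes in $H^{2m}(X,\mathbb Z)$, modulo algebraic classes, form a cyclic group of order exactly $D$. In particular the integral Hodge conjecture fails for very general sextic threefolds, quartic fivefolds and cubic ninefolds.

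The bound for hypersurfaces is optimal. If $d\ge 2$ and $(m-1)(d-2)\le3$, every hypersurface of degree $d$ in $\mathbb P^{2m}$ contains a linear $\mathbb P^{m-1}$ (see [DM]).

### Previous results

Green [Gr] and Voisin (see [Vo, Ch. 7]) proved that the image of the Abel–Jacobi map is *torsion* for the hypersurfaces in Theorem B. Nagel [Na] extended this to the complete intersections in Theorem B. We use these theorems. For the threefolds of Theorem A it is also known that $CH^2(X)$ is torsion free (see [BE], [PR]). That does not give A(1), because a cycle with torsion Abel–Jacobi invariant is not known to be torsion.

Towards A(2), Wu [Wu] treated curves of degree at most $2d-2$. Kollár [Ko] and Debarre–Hulek–Spandaw [DHS] obtained partial divisibility for special $d$ by degeneration. The best previous result is due to Paulsen [Pa]. He proved A(2) for a set of degrees of density about $1.6\%$, the smallest being $d=5005$, and gave an analogue in higher dimension. He also disproved the integral Hodge conjecture for a set of degrees of density one, leaving every prime degree open. For general complete intersections of large multidegree, Chen–Church–Zhao [CCZ] proved that every curve has degree at least $D$.

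We do not address the stronger conjectures of [GH] on algebraic and rational equivalence, nor subvarieties of dimension less than $m-1$.

### Method

Farb, Kisin and Wolfson [FKW] bound essential dimension using the following principle: differential forms on the reduction of $X$ modulo $p$ detect classes in $H^*(X,\mathbb F_p)$, and they continue to do so after a closed subset is deleted.

We use this principle to bound denominators. From forms in characteristic $p$ we construct a linear map on $H^{2m-1}(X,\mathbb Z_p(m))$ which is nonzero modulo $p$. It *extends integrally* to the complement of any codimension $m$ subset, and the extension kills Galois-invariant classes (§3). It follows that a Galois-invariant class with integral residues is itself integral (Theorem 4.1). Both parts of Theorem B are deduced from this.

The prismatic argument of [FKW] requires $p$ to be large compared with the cohomological degree, and we need every prime. Since $X$ is generic we may choose its reduction to be ordinary. We therefore use the ordinary form of the principle, which goes back to Bloch–Kato [BK] and Bloch–Esnault [BE]. Combining it with irreducibility of monodromy is an idea of [BE]. The idea of deducing A(2) from A(1) is in [GH]; we give a separate argument in §6.

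## 2. Setup and monodromy

Fix $m$ and $(d_i)$ as in Theorem B, and put $n=2m-1$ and $N=n+s$. Let $U$ be the $\mathbb Q$-variety of tuples $(F_1,\dots,F_s)$ defining smooth complete intersections of this type in $\mathbb P^N$. We use the numerical hypotheses only through two facts.

**(T)** *For very general $u\in U(\mathbb C)$, the image of the Abel–Jacobi map of $X_u$ is torsion.* This is the theorem of Green, Voisin and Nagel.

**(H)** *We have $h^{q,n-q}\ne0$ for some $q>m$.* By [De, §2], this holds when $\sum d_i+(m-2)d_1\ge N+1$, that is, when
$$s+\sum_i(d_i-2)+(m-2)(d_1-2)\ge4.$$
This inequality holds in every case of Theorem B.

From now on $X=\{F_1=\dots=F_s=0\}\subset\mathbb P^N_{\mathbb C}$, where the coefficients of the $F_i$ are algebraically independent over $\mathbb Q$. We prove Theorem B for every such $X$.

Let $k_0\subset\mathbb C$ be the field generated by the coefficients. It is the function field of $U$. Hence ${\rm Aut}(\mathbb C/k_0)$ surjects onto $\pi_1^{\text{ét}}(U')$ for every dense open $U'\subset U$. In the fibre at $X$ of a lisse sheaf on $U'$, anything fixed or preserved by ${\rm Aut}(\mathbb C/k_0)$ is therefore fixed or preserved by $\pi_1(U'(\mathbb C))$.

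The integral cohomology of $X$ is torsion free. The degree identifies $H^{2m}(X,\mathbb Z)\cong H_{2m-2}(X,\mathbb Z)$ with $\mathbb Z$. Put
$$V=H^n(X,\mathbb Z(m)),\qquad Y=\{F_1=\dots=F_{s-1}=0\}.$$
By (H), $V\ne0$. The variety $Y$ is smooth of dimension $2m$, and $Y=\mathbb P^{2m}$ if $s=1$.

Choose a Lefschetz pencil $X_t=Y\cap\{F_s+tF'=0\}$ with $X_\infty$ smooth. Let $\Gamma$ be the fundamental group, based at $0$, of the complement in $\mathbb C$ of the critical values. It maps to $\pi_1(U(\mathbb C))$.

**Lemma 2.1.**

(a) *For every prime $p$, the $\Gamma$-module $V/p$ is irreducible.*

(b) *No nonzero vector of $V\otimes\mathbb Q_p$ is fixed by a finite index subgroup of $\Gamma$.*

(c) *The $\Gamma$-coinvariants of $H_{2m}(Y,X;\mathbb Z)$ are zero.*

*Proof.* Choose a standard system of paths to the critical values. Let $\tau_i\in\Gamma$ be the corresponding loops, $\Delta_i\in H_{2m}(Y,X)$ the thimbles, and $\delta_i=\partial\Delta_i\in H_n(X)$ the vanishing cycles. Let $\mathcal Y\subset Y\times\mathbb C$ be the total space of the pencil over $\mathbb C$. We use three standard facts ([La], [Vo, Ch. 2–3]):

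- the thimbles generate $H_{2m}(\mathcal Y,X)$;
- the $\delta_i$ are conjugate under $\Gamma$ up to sign;
- $\tau_ix=x\pm\langle x,\delta_i\rangle\delta_i$ for $x\in H_n(X)$.

The inclusion $(Y\setminus X_\infty,X\setminus X_\infty)\to(Y,X)$ factors through $(\mathcal Y,X)$. It is surjective on $H_{2m}$, because the next term of the Gysin sequence is $H_{2m-2}(X_\infty,X\cap X_\infty)=0$. So the $\Delta_i$ generate $H_{2m}(Y,X)$.

Since $H_n(Y)=0$, the map $\partial\colon H_{2m}(Y,X)\to H_n(X)$ is onto. Hence the $\delta_i$ generate $H_n(X)\cong V$, which is a nonzero lattice with unimodular intersection form. As they are conjugate up to sign, they are all primitive.

(a) Let $x\ne0$ lie in a submodule of $V/p$. Then $\langle x,\delta_i\rangle\ne0$ in $\mathbb F_p$ for some $i$. So the submodule contains $\delta_i$, and hence every $\delta_j$.

(b) Such a vector is fixed by a positive power of each $\tau_i$. It is therefore orthogonal to every $\delta_i$, and so is zero.

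(c) Let $B\subset\mathbb C$ be a thin disc around the $i$-th path. The map
$$H_{2m}(Y,X)=H_{2m}(Y\times B,X)\longrightarrow H_{2m}(Y\times B,\mathcal Y|_B)$$
is $\tau_i$-invariant. Its kernel is the image of $H_{2m}(\mathcal Y|_B,X)$, which is generated by $\Delta_i$. Hence $\tau_iy-y\in\mathbb Z\Delta_i$ for every $y\in H_{2m}(Y,X)$. Taking boundaries determines the coefficient:
$$\tau_iy-y=\pm\langle\partial y,\delta_i\rangle\Delta_i .$$
Since $\delta_i$ is primitive and $\partial$ is onto, we can choose $y$ with $\langle\partial y,\delta_i\rangle=1$. So every $\Delta_i$ vanishes in the coinvariants. ∎

## 3. A $p$-adic map that extends to open subsets

Fix a prime $p$. Let $k=\overline{\mathbb F}_p$, $W=W(k)$ and $L_0=W[1/p]$, and let $\bar L$ be an algebraic closure of $L_0$. For a finite extension $L$ of $L_0$, write $G_L={\rm Gal}(\bar L/L)$.

Write $Z\Omega^j$ and $B\Omega^j$ for the sheaves of closed and exact forms. A smooth proper $k$-variety is *ordinary* if all cohomology groups of all the $B\Omega^j$ vanish. Illusie [I1] proved that a general complete intersection over $k$, of any multidegree, is ordinary.

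Let $\mathcal X\subset\mathbb P^N_W$ be a smooth complete intersection of our type whose special fibre $\mathcal X_k$ is ordinary. Put $\bar X=\mathcal X_{\bar L}$.

**Proposition 3.1.** *There are a finite free $\mathbb Z_p$-module $M$ with an action of $G_{L_0}$ and a homomorphism $\rho\colon H^n(\bar X,\mathbb Z_p(m))\to M$ with the following properties.*

(a) *The reduction of $\rho$ modulo $p$ is nonzero.*

(b) *For every finite extension $L/L_0$, we have $M^{G_L}=0$.*

(c) *For every such $L$ and every closed $Z\subset\mathcal X_L$ of codimension at least $m$, the map $\rho$ factors through a $G_L$-equivariant homomorphism*
$$\rho_Z\colon H^n(\bar X\setminus Z_{\bar L},\mathbb Z_p(m))\to M.$$

We first state what we need from Bloch–Kato. All sheaves are étale sheaves on $\mathcal X_k$. Let $i$ and $j$ be the inclusions of the special and generic fibres of $\mathcal X_{\mathcal O_L}$. Put
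$$\mathcal K^q_{r,L}=i^*R^qj_*\mathbb Z/p^r(q),\qquad \mathcal K^q_r=\varinjlim_L\mathcal K^q_{r,L}.$$

**(BK1)** [BK, Theorem 1.4 and Corollary 1.4.1]. The sheaf $\mathcal K^q_{r,L}$ is locally generated by symbols. The sheaf $\mathcal K^q_{1,L}$ has a finite filtration, each of whose graded pieces is one of
$$\Omega^q_{\log}\oplus\Omega^{q-1}_{\log},\qquad \Omega^{q-1},\qquad B\Omega^q\oplus B\Omega^{q-1}.$$

**(BK2)** [BK, §§7–9]; see also [I2]. Since $\mathcal X_k$ is ordinary, the Galois-equivariant map $\mathcal K^q_r\to W_r\Omega^q_{\log}$, given on symbols by $d\log$, induces isomorphisms on all cohomology groups. Moreover
$$H^a(\mathcal X_k,\Omega^q_{\log})\otimes_{\mathbb F_p}k\cong H^a(\mathcal X_k,\Omega^q).$$

It follows that $G_{L_0}$ acts trivially on $H^a(\mathcal X_k,\mathcal K^q_r)$, and that $H^a(\mathcal X_k,\mathcal K^q_1)$ has dimension $h^{q,a}$. The Hodge numbers of a smooth complete intersection do not depend on the characteristic, and they vanish unless $a+q=n$ or $a=q$ [De, §1].

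*Proof of Proposition 3.1.* Let $\Psi_r=R\Psi\,\mathbb Z/p^r(m)$ be the complex of nearby cycles. Its $q$-th cohomology sheaf is $\mathcal K^q_r(m-q)$. By proper base change,
$$H^n(\mathcal X_k,\Psi_r)=H^n(\bar X,\mathbb Z/p^r(m)).$$
Define
$$T_r=\tau_{>m}\Psi_r,\qquad M_r=H^n(\mathcal X_k,T_r),\qquad M=\varprojlim_r M_r,$$
and let $\rho$ be induced by the maps $\Psi_r\to T_r$.

*Freeness.* By generation by symbols, the reduction maps $\mathcal K^q_{r+r'}\to\mathcal K^q_r$ are onto for all $q$. So the long exact sequences of nearby cycle sheaves break into short exact sequences
$$0\to\mathcal K^q_{r'}\to\mathcal K^q_{r+r'}\to\mathcal K^q_r\to0.\tag{1}$$
Consequently there are distinguished triangles $T_{r'}\to T_{r+r'}\to T_r$.

Consider the spectral sequence
$$E_2^{a,q}=H^a(\mathcal X_k,\mathcal K^q_r)(m-q)\quad(q>m)\quad\Longrightarrow\quad H^{a+q}(\mathcal X_k,T_r).\tag{2}$$
For $r=1$, every nonzero term has total degree either $n$ or at least $2m+2=n+3$. Hence $H^{n\pm1}(\mathcal X_k,T_1)=0$, and $M_1$ has dimension
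$$b=\sum_{q>m}h^{q,n-q}.$$
By (H), $b>0$.

By induction, $H^{n\pm1}(\mathcal X_k,T_r)=0$ for all $r$. So the sequences $0\to M_{r'}\to M_{r+r'}\to M_r\to0$ are exact, and $|M_r|=p^{rb}$. The composite $M_{r+1}\twoheadrightarrow M_r\hookrightarrow M_{r+1}$ is multiplication by $p$, so $M_{r+1}/p=M_1$. Therefore $M_r\cong(\mathbb Z/p^r)^b$, the module $M$ is free of rank $b$, and $M/p=M_1$.

(a) The reduction of $\rho$ is the map $H^n(\bar X,\mathbb Z/p(m))\to M_1$. Its kernel is a quotient of $H^n(\mathcal X_k,\tau_{\le m}\Psi_1)$, which has dimension at most
$$\sum_{q\le m}h^{q,n-q}=\dim H^n(\bar X,\mathbb Z/p)-b.$$
Since $b>0$, the map is nonzero.

(b) Let $\chi$ be the cyclotomic character. By (2) and (BK2), for each $\sigma\in G_L$ the operator
$$\prod_{q=m+1}^{n}\bigl(\sigma-\chi(\sigma)^{m-q}\bigr)$$
kills every $M_r$, and hence $M$. The group $\chi(G_L)$ is open in $\mathbb Z_p^\times$, so we can choose $\sigma$ with $\chi(\sigma)$ of infinite order. An invariant vector is then killed by the nonzero scalar $\prod_q(1-\chi(\sigma)^{m-q})$. It is zero because $M$ is free.

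(c) Let $\mathcal Z$ be the closure of $Z$ in $\mathcal X_{\mathcal O_L}$. It is flat over $\mathcal O_L$, so $\mathcal Z_k$ has codimension at least $m$ in $\mathcal X_k$. Consider the following property of a sheaf $\mathcal F$:
$$H^a_{\mathcal Z_k}(\mathcal X_k,\mathcal F)=0\quad\text{for all }a<m.\tag{3}$$
Vector bundles satisfy (3), by depth. So do $Z\Omega^q$ and $B\Omega^q$, since their Frobenius pushforwards are vector bundles. So does $\Omega^q_{\log}$, by the exact sequence
$$0\to\Omega^q_{\log}\to Z\Omega^q\xrightarrow{\,1-C\,}\Omega^q\to0,$$
where $C$ is the Cartier operator. Property (3) is preserved by extensions and filtered colimits. By (BK1) and (1), it therefore holds for every $\mathcal K^q_r$.

The cohomology sheaves of $T_r$ lie in degrees at least $m+1$. Hence $H^c_{\mathcal Z_k}(\mathcal X_k,T_r)=0$ for $c\le 2m=n+1$, and restriction is an isomorphism
$$M_r\xrightarrow{\ \sim\ }H^n(\mathcal X_k\setminus\mathcal Z_k,T_r).$$
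Now form the composite
$$H^n(\bar X\setminus Z_{\bar L},\mathbb Z/p^r(m))\to H^n(\mathcal X_k\setminus\mathcal Z_k,\Psi_r)\to H^n(\mathcal X_k\setminus\mathcal Z_k,T_r)\cong M_r .$$
The first arrow is restriction to the special fibre of $\mathcal X_{\mathcal O_{\bar L}}\setminus\mathcal Z_{\mathcal O_{\bar L}}$, and is defined without any properness assumption. These maps are $G_L$-equivariant, compatible as $r$ varies, and compatible with restriction from $\bar X$. Their limit is $\rho_Z$. ∎

## 4. The integrality theorem

We return to the complex variety $X$ of §2. Let $Z\subset X$ be closed of pure codimension $m$. Let $C_Z$ be the free abelian group on its irreducible components. For any coefficient group $R$, purity gives an exact sequence
$$0\to H^n(X,R(m))\to H^n(X\setminus Z,R(m))\xrightarrow{\rm res}C_Z\otimes R\to H^{2m}(X,R(m)).\tag{4}$$
The same holds with $X$ replaced by a Zariski open subset.

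Put $E_Z=H^n(X\setminus Z,\mathbb Z(m))$, and let $C_Z^0\subset C_Z$ be the subgroup of homologically trivial cycles. We obtain an exact sequence of lattices
$$0\to V\to E_Z\xrightarrow{\rm res}C^0_Z\to0.\tag{5}$$

By comparison with étale cohomology, each $\sigma\in{\rm Aut}(\mathbb C/k_0)$ induces an isomorphism $E_Z\otimes\mathbb Z_p\to E_{\sigma Z}\otimes\mathbb Z_p$, compatible with residues. Call $e\in E_Z\otimes\mathbb Q_p$ a **Tate class** if it is fixed by ${\rm Aut}(\mathbb C/K)$ for some finitely generated field $K$, with $k_0\subset K\subset \mathbb C$, over which $Z$ is defined. Tate classes are preserved by linear combinations, by enlarging $Z$, and by ${\rm Aut}(\mathbb C/k_0)$.

**Theorem 4.1.** *Let $p$ be any prime, and let $e\in E_Z\otimes\mathbb Q_p$ be a Tate class with ${\rm res}(e)\in C_Z^0\otimes\mathbb Z_p$. Then $e\in E_Z\otimes\mathbb Z_p$.*

*Proof.* By (5) we can write $e=e_0+v$ with $e_0\in E_Z\otimes\mathbb Z_p$ and $v\in V\otimes\mathbb Q_p$. The class $t(e)$ of $v$ in $V\otimes\mathbb Q_p/\mathbb Z_p$ is well defined, and it does not change when $Z$ is enlarged. As $(Z,e)$ ranges over all pairs as in the theorem, the classes $t(e)$ form a subgroup
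$$A\subset V\otimes\mathbb Q_p/\mathbb Z_p$$
which is stable under ${\rm Aut}(\mathbb C/k_0)$. We must show that $A=0$.

Choose a smooth ordinary complete intersection of our type over $k$. Each residue class in $W$ is uncountable, so we can lift its coefficients to elements of $W$ that are algebraically independent over $\mathbb Q$. This gives a scheme $\mathcal X$ as in §3.

Both $\mathbb C$ and $\bar L$ are algebraically closed of characteristic zero and have the cardinality of the continuum. So there is a field isomorphism $\mathbb C\cong\bar L$ taking the coefficients of $X$ to those of $\mathcal X$. Fix one. It identifies $X$ with $\bar X$, and Proposition 3.1 gives a map $\rho\colon V\otimes\mathbb Z_p\to M$.

Let $(Z,e)$ be any pair as above, and let $K$ be a field as in the definition of a Tate class. Since $K$ is finitely generated, $L=L_0K$ is finite over $L_0$. The group $G_L$ is contained in ${\rm Aut}(\mathbb C/K)$, so it fixes $e$. By Proposition 3.1(b) and (c), $\rho_Z(e)=0$ in $M[1/p]$. Hence
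$$\rho(v)=-\rho_Z(e_0)\in M.$$
Thus $\rho\otimes\mathbb Q_p/\mathbb Z_p$ kills $A$.

It follows that the $p$-torsion subgroup $A[p]\subset V/p$ lies in the kernel of $\rho$ modulo $p$. By Proposition 3.1(a), it is a proper subspace. It is stable under ${\rm Aut}(\mathbb C/k_0)$, hence under $\Gamma$. By Lemma 2.1(a) it is zero. Since $A$ is a $p$-primary torsion group, $A=0$. ∎

## 5. Vanishing of the Abel–Jacobi map

The sequence (5) is an extension of mixed Hodge structures. With our twist, $V$ has weight $-1$, and $J(X)=V_{\mathbb C}/(F^0V_{\mathbb C}+V)$.

We use the standard description of the Abel–Jacobi map [Ja, §9]. For $z\in C_Z^0$, choose lifts $e_0\in E_Z$ and $e_F\in F^0(E_Z\otimes\mathbb C)$. Then $AJ(z)$ is the class of $e_0-e_F$, up to a sign convention. In particular, $AJ(z)=0$ if $z$ has a lift in $E_Z\cap F^0$.

**Lemma 5.1.** *Every $z\in C_Z^0$ has a lift $e_z\in(E_Z\otimes\mathbb Q)\cap F^0$ which is a Tate class for every prime $p$.*

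*Proof.* Choose a finitely generated field $K\supset k_0$ in $\mathbb C$ over which every component of $Z$ is defined. Let $k_1$ be the algebraic closure of $\mathbb Q$ in $K$. Choose a smooth, geometrically connected $k_1$-variety $S$ with function field $K$, such that $k_0\subset K$ is induced by a dominant morphism $S\to U$. The inclusion $K\subset\mathbb C$ gives a base point of the connected complex manifold $S(\mathbb C)$.

Spread out $Z$ and $z$ over $S$. After shrinking $S$, the sequence (5) is the fibre of an exact sequence of local systems
$$0\to\mathbb V\to\mathbb E\to C^0_Z\to0$$
on $S(\mathbb C)$, with constant quotient. Its tensor product with $\mathbb Z_p$ comes from lisse sheaves on $S$.

The family of cycles defines a holomorphic normal function $\nu$ on $S(\mathbb C)$. By (T) and the dominance of $S\to U$, the value of $\nu$ at a very general point is torsion. By Baire's theorem and analytic continuation, $c\nu=0$ for some integer $c\ge1$.

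Locally on $S(\mathbb C)$, the section $\nu$ is therefore represented by a flat section $v$ of $\mathbb V_{\mathbb Q}$. Let $e_0$ be a local flat integral lift of $z$. After changing $v$ by an integral flat section, $e_0-v$ lies in $F^0$ at every nearby point. A rational lift of $z$ in $F^0$ is unique, because $V_{\mathbb Q}\cap F^0=0$ in weight $-1$. So these local sections glue. Their value at the base point is a lift
$$e_z\in(E_Z\otimes\mathbb Q)\cap F^0$$
which is invariant under $\pi_1(S(\mathbb C))$.

The image of $\pi_1(S(\mathbb C))$ in $\pi_1(U(\mathbb C))$ has finite index, since $S\to U$ is dominant. By Lemma 2.1(b), $e_z$ is thus the only lift of $z$ in $E_Z\otimes\mathbb Q_p$ fixed by the geometric fundamental group of $S$. That group is normal in $\pi_1^{\text{ét}}(S)$, and $\pi_1^{\text{ét}}(S)$ fixes $z$. By uniqueness, $e_z$ is fixed by $\pi_1^{\text{ét}}(S)$, and hence by ${\rm Aut}(\mathbb C/K)$. ∎

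**Proof of Theorem B(1).** Let $z$ be a homologically trivial cycle of codimension $m$, with support $Z$. By Lemma 5.1 and Theorem 4.1, the rational class $e_z$ lies in $E_Z\otimes\mathbb Z_p$ for every $p$. Hence $e_z\in E_Z\cap F^0$, and $AJ(z)=0$. ∎

## 6. Degrees

Let $\Pi\subset\mathbb P^N$ be a coordinate subspace of codimension $m$. Put $\Lambda=Y\cap\Pi$ and $\lambda=X\cap\Pi$. Since the coefficients of the $F_i$ are algebraically independent, these are smooth complete intersections, of dimensions $m$ and $m-1\ge1$. They are connected and defined over $k_0$, and $\lambda$ has degree $D$.

**Lemma 6.1.** *Let $R=\mathbb Q_p/\mathbb Z_p(m)$. No nonzero element of $H^n(X\setminus\lambda,R)$ is fixed by ${\rm Aut}(\mathbb C/k_0)$.*

*Proof.* We first show that there is a natural injection
$$H^n(X\setminus\lambda,R)\hookrightarrow H^{2m}(Y\setminus\Lambda,X\setminus\lambda;R)\cong H^{2m}(Y,X;R).\tag{6}$$

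By the Lefschetz hyperplane theorem, $H^n(Y,R)=0$. The Gysin map $H^0(\Lambda,R(-m))\to H^{2m}(Y,R)$ is identified with the restriction $H^{2m}(\mathbb P^N,R)\to H^{2m}(Y,R)$, which is injective by the same theorem. Hence $H^n(Y\setminus\Lambda,R)=0$. So the coboundary map in (6) is injective.

The isomorphism in (6) comes from the Gysin sequence for pairs, which applies because $\Lambda$ is transverse to $X$. The adjacent terms are $H^0(\Lambda,\lambda;R(-m))$ and $H^1(\Lambda,\lambda;R(-m))$. Both vanish by the Lefschetz theorem, as $\dim\Lambda=m\ge2$.

Let $U''\subset U$ be the open set where $Y$ is also smooth. Let $U'\subset U''$ be the open set where, in addition, $\Lambda$ and $\lambda$ are smooth of the expected dimensions. Then (6) is a map of local systems on $U'(\mathbb C)$, and its target extends to $U''(\mathbb C)$.

An element fixed by ${\rm Aut}(\mathbb C/k_0)$ is fixed by $\pi_1(U'(\mathbb C))$, which surjects onto $\pi_1(U''(\mathbb C))$. Its image under (6) is therefore fixed by $\Gamma$. Since $R$ is divisible,
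$$H^{2m}(Y,X;R)={\rm Hom}\bigl(H_{2m}(Y,X;\mathbb Z),R\bigr).$$
This group has no nonzero $\Gamma$-invariants, by Lemma 2.1(c). ∎

**Proof of Theorem B(2).** By taking linear sections, it suffices to treat a subvariety $z\subset X$ of dimension $m-1$. Let $a=\deg z$ and $Z=z\cup\lambda$. The cycle $Dz-a\lambda$ has degree zero, so it is homologically trivial.

Fix a prime $p$, and let $R$ be as in Lemma 6.1. By Lemma 5.1,
$$e=\tfrac1D\,e_{Dz-a\lambda}\in E_Z\otimes\mathbb Q_p$$
is a Tate class with residue $z-\frac aD\lambda$.

The image of $e$ in $H^n(X\setminus Z,R)$ has zero residue away from $\lambda$. By (4), applied to $X\setminus\lambda$, it is the restriction of a unique class
$$\varepsilon\in H^n(X\setminus\lambda,R).$$
The residue of $\varepsilon$ along $\lambda$ is $-a/D\in\mathbb Q_p/\mathbb Z_p$.

Let $\sigma\in{\rm Aut}(\mathbb C/k_0)$. Since $\sigma\lambda=\lambda$, the difference $\sigma e-e$ is a Tate class on $X\setminus(Z\cup\sigma Z)$ with residue $\sigma z-z$. This is an integral, homologically trivial cycle. By Theorem 4.1, $\sigma e-e$ is integral, so its image with coefficients in $R$ is zero.

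Thus $\sigma\varepsilon$ and $\varepsilon$ have the same restriction to $X\setminus(Z\cup\sigma Z)$. That restriction map is injective by (4), so $\sigma\varepsilon=\varepsilon$.

Lemma 6.1 now gives $\varepsilon=0$. Taking the residue along $\lambda$, we find $a/D\in\mathbb Z_p$. This holds for every prime $p$, so $D$ divides $a$. ∎

Theorem A is the case $m=2$, $s=1$.

## References

[BE] S. Bloch, H. Esnault, *The coniveau filtration and non-divisibility for algebraic cycles*, Math. Ann. 304 (1996).

[BK] S. Bloch, K. Kato, *$p$-adic étale cohomology*, Publ. Math. IHÉS 63 (1986), 107–152.

[CCZ] N. Chen, B. Church, J. Zhao, *Curves on complete intersections and measures of irrationality*, arXiv:2406.12101.

[De] P. Deligne, *Cohomologie des intersections complètes*, SGA 7 II, Exposé XI, Lecture Notes in Math. 340 (1973).

[DHS] O. Debarre, K. Hulek, J. Spandaw, *Very ample linear systems on abelian varieties*, Math. Ann. 300 (1994).

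[DM] O. Debarre, L. Manivel, *Sur la variété des espaces linéaires contenus dans une intersection complète*, Math. Ann. 312 (1998).

[FKW] B. Farb, M. Kisin, J. Wolfson, *Essential dimension via prismatic cohomology*, Duke Math. J. 173 (2024).

[GH] P. Griffiths, J. Harris, *On the Noether–Lefschetz theorem and some remarks on codimension-two cycles*, Math. Ann. 271 (1985).

[Gr] M. Green, *Griffiths' infinitesimal invariant and the Abel–Jacobi map*, J. Differential Geom. 29 (1989).

[I1] L. Illusie, *Ordinarité des intersections complètes générales*, The Grothendieck Festschrift II, Birkhäuser (1990).

[I2] L. Illusie, *Réduction semi-stable ordinaire, cohomologie étale $p$-adique et cohomologie de de Rham*, Astérisque 223 (1994), 209–220.

[Ja] U. Jannsen, *Mixed Motives and Algebraic K-Theory*, Lecture Notes in Math. 1400 (1990).

[Ko] J. Kollár, in *Trento examples*, Classification of Irregular Varieties, Lecture Notes in Math. 1515 (1992).

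[La] K. Lamotke, *The topology of complex projective varieties after S. Lefschetz*, Topology 20 (1981).

[Na] J. Nagel, *The Abel–Jacobi map for complete intersections*, Indag. Math. 8 (1997).

[Pa] M. Paulsen, *On the degree of algebraic cycles on hypersurfaces*, J. Reine Angew. Math. 790 (2022); arXiv:2109.06303.

[PR] D. Patel, G. V. Ravindra, *Lefschetz theorems for torsion algebraic cycles in codimension 2*, Adv. Math. 316 (2017).

[Vo] C. Voisin, *Hodge Theory and Complex Algebraic Geometry II*, Cambridge University Press (2003).

[Wu] X. Wu, *On a conjecture of Griffiths–Harris generalizing the Noether–Lefschetz theorem*, Duke Math. J. 60 (1990).
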